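\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\newtheorem{corAlph}[thmAlph]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fol}{\text{\textup{F\o l}}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Fix}{Fix}

\title{Uniform exponential growth and uniform non-amenability for CAT(0) groups of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group acting geometrically on a CAT(0) space without $3$-flats is virtually abelian or has uniform exponential growth, with one bound for all of its finitely generated subgroups. For proper semisimple actions on two-dimensional CAT(0) spaces no cocompactness is needed, and the bound depends only on the orders of the finite subgroups. In particular, one constant works for the fundamental groups of all compact nonpositively curved $2$-complexes. In both settings we prove the stronger property of uniform non-amenability, and we show that this property fails in dimension three.
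\end{abstract}

\maketitle

\section{Introduction}

This article concerns uniform exponential growth for groups acting on CAT(0) spaces that carry no cubical structure. For a finite subset $S$ of a group, let $B(n,S)$ be the set of elements given by words of length at most $n$ in $S$. For a finitely generated group $H$, put
$$ w(H) := \inf_S \lim_{n\to\infty} |B(n,S)|^{1/n}, $$
where $S$ runs over the finite generating sets of $H$. The group $H$ has \emph{uniform exponential growth} if $w(H)>1$.

Exponential growth is known to be uniform for hyperbolic groups \cite{Koubi}, relatively hyperbolic groups \cite{Xie}, linear groups in characteristic zero \cite{EMO}, discrete isometry groups of manifolds of pinched negative curvature \cite{BCG}, and many groups acting on products of hyperbolic spaces \cite{BF,WY}. It is not uniform in general \cite{Wilson}. Sauer and Schesler \cite{SS} recently showed that it is not uniform for Thompson's group $V$, which acts properly on an infinite-dimensional CAT(0) cube complex.

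The basic question in nonpositive curvature is whether every CAT(0) group that is not virtually abelian has uniform exponential growth. Kar and Sageev \cite{KS} proved this alternative for groups acting freely on CAT(0) square complexes. Gupta, Jankiewicz and Ng \cite{GJN}, whose paper is our starting point, removed the freeness assumption and also treated cube complexes with isolated flats. These proofs play ping-pong with hyperplanes. For general two-dimensional complexes \cite{BB,OP} and for spaces without $3$-flats \cite{Stadler} there are forms of the Tits alternative, but they give no bound that is uniform over generating sets.

We obtain such bounds in both of these settings. They follow from a lower bound on the following quantity.

\begin{defn}[F\o lner constant]
For a finite subset $S$ of a group $G$, let
$$ \Fol(S) := \inf_\mu\, \max_{s\in S} \|s\mu-\mu\|_1, $$
where $\mu$ runs over the finitely supported probability measures on $G$.
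\end{defn}

The group $\la S\ra$ is amenable exactly when $\Fol(S)=0$. Taking $\mu$ uniform on a ball gives
\begin{equation}\label{eq:growth}
|B(n+1,S)| \geq \big(1+\tfrac12\Fol(S)\big)\,|B(n,S)| .
\end{equation}
Taking $\mu=|\xi|^2$ shows that every unit vector $\xi\in\ell^2(G)$ is moved at least $\frac12\Fol(S)$ by some $s\in S$. A positive lower bound for $\Fol(S)$ over all generating sets is called \emph{uniform non-amenability}. See \cite{Shalom,Osin,ABLRSV} for this notion and its variants, and \cite{BG} for the case of linear groups.

In our first theorem, dimension means geometric dimension (Section~\ref{subsec:dim}). The space need not be a complex, nor locally compact.

\begin{thmAlph}\label{thm:A}
For every $m\geq1$ there is $\eps=\eps(m)>0$ with the following property. Let $G$ act properly by semisimple isometries on a complete CAT(0) space of dimension at most $2$, and suppose that the finite subgroups of $G$ have order at most $m$. Then for every finite $S\subset G$, either $\la S\ra$ is virtually abelian or $\Fol(S)\geq\eps$.

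In particular, every finitely generated $H\leq G$ is virtually abelian or satisfies $w(H)\geq 1+\eps/2$.
\end{thmAlph}

\begin{corAlph}\label{cor:B}
There is an absolute constant $w_0>1$ such that every finitely generated group $H$ acting freely and cellularly on a CAT(0) polygonal complex with finitely many shapes is virtually abelian or satisfies $w(H)\geq w_0$. For actions whose cell stabilizers have order at most $m$, the same holds with a constant depending only on $m$.
\end{corAlph}

The constant $w_0$ does not depend on the shapes. When $H$ is hyperbolic it does not depend on a hyperbolicity constant either, unlike the bounds in \cite{Koubi,BF}.

For geometric actions only the large-scale dimension matters. We say that a CAT(0) space has \emph{rank at most two} if it contains no isometric copy of $\R^3$.

\begin{thmAlph}\label{thm:C}
Let $G$ act geometrically on a proper CAT(0) space of rank at most two. There is $\eps>0$ such that for every finite $S\subset G$, either $\la S\ra$ is virtually abelian or $\Fol(S)\geq\eps$.

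In particular, every finitely generated $H\leq G$ is virtually abelian or satisfies $w(H)\geq 1+\eps/2$.
\end{thmAlph}

As statements about F\o lner constants, both theorems are sharp. A torsion-free group of Leary and Minasyan acts geometrically on a three-dimensional CAT(0) space and is non-amenable, but not uniformly so (Example~\ref{ex:LM}). The dependence on $m$ is also necessary (Example~\ref{ex:torsion}). We do not settle uniform exponential growth in the presence of $3$-flats. Our constants are not effective and we produce no free semigroups. For square complexes, \cite{KS,GJN} give explicit growth bounds, and \cite{GJN} allows improper actions.

\medskip

The proofs are by contradiction. Given sets $S_n$ with $\Fol(S_n)\to0$, we average distance functions against almost invariant measures and pass to rescaled ultralimits. The averaging follows the work of Adams and Ballmann \cite{AB} and of Caprace and Lytchak \cite{CL} on amenable groups. Barycenters were applied to uniform growth in \cite{BCG}, and ultralimits are used to prove fixed point theorems for a single group in \cite{IK,HIJKW}.

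For a sequence of groups an invariant flat in the limit is not yet a contradiction, because the interesting part of the action may take place at a smaller scale. We therefore pass to commutators and rescale again. Each such step can multiply the F\o lner constant, so the measures can be used only boundedly many times. We show that boundedly many steps produce a set that generates a group which is not virtually abelian and that fixes a flat disc in some limit. From then on we need no measures. The disc has top dimension, which lets us continue taking commutators, in the manner of Zassenhaus and Ghys \cite{Ghys}, until we contradict properness.

\subsection*{Organization}
Section~\ref{sec:background} collects facts about CAT(0) spaces. In Section~\ref{sec:commutators} we show that short commutators generate a group that is not virtually abelian. Section~\ref{sec:blowups} sets up the limits and the averaged functions. We rule out fixed discs in Section~\ref{sec:discs} and certain fixed segments in Section~\ref{sec:segments}. Theorems~\ref{thm:A} and~\ref{thm:C} are proved together in Section~\ref{sec:proof}. Section~\ref{sec:applications} contains the proof of Corollary~\ref{cor:B} and the examples.

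\section{Background}\label{sec:background}

Our general reference is \cite{BH}. All CAT(0) spaces are complete. An action is \emph{proper} if every point is the center of a ball $B$ such that $gB\cap B\neq\emptyset$ for only finitely many $g$. It is \emph{geometric} if it is proper and cocompact.

A \emph{symmetric set} is a finite subset of a group that contains $1$ and is closed under inversion. For a symmetric set $S$ of isometries, the displacement function
$$\varphi_S(x):=\max_{s\in S}d(x,sx)$$
is convex and $2$-Lipschitz.

\subsection{Lines, flats and convex functions}
Let $Z$ be a CAT(0) space. The completed space of directions $\Sigma_yZ$ at a point $y$ is CAT(1). The union of the flats parallel to a given $k$-flat is closed and convex, and it splits as $\R^k\times Y$. Isometries preserving the parallel class preserve this splitting; see \cite[II.2.14]{BH} and \cite[Section~2.3]{KL}.

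A \emph{cross} is a union of four rays that is isometric to the union of the coordinate axes in $\R^2$.

\begin{lem}\label{lem:cross}
The convex hull of a cross in $Z$ is a $2$-flat.
\end{lem}
\begin{proof}
Let $\Lambda,\Lambda'$ be the two lines of the cross. Let $b^\pm$ be the Busemann functions of the ends of $\Lambda$ that vanish at the center. Then $b^++b^-\geq0$ on $Z$, and $b^+=b^-=0$ on $\Lambda'$. So the two rays from a point of $\Lambda'$ to the ends of $\Lambda$ form a path along which $b^+$ changes at unit speed. This path is a line parallel to $\Lambda$. Hence $\Lambda'$ lies in the slice $\{0\}\times Y$ of the parallel set of $\Lambda$, and $\R\times\Lambda'$ is the required flat.
\end{proof}

For a convex Lipschitz function $b$, write $\partial_yb(u)$ for its one-sided derivative along a geodesic that leaves $y$ in the direction $u$.

\begin{lem}\label{lem:variation}
Let $b\colon Z\to\R$ be convex and $1$-Lipschitz. Suppose that $b$ decreases at unit speed along a geodesic $r$ leaving $y$ in the direction $v$. Then $\partial_yb(u)=-\cos\angle(v,u)$ for every geodesic direction $u$ at $y$.
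\end{lem}
\begin{proof}
Let $c$ be a geodesic with direction $u$, and put $a=\partial_yb(u)$ and $\theta=\angle(v,u)$. The inequality $b(c(t))\leq b(r(s))+d(r(s),c(t))$ and the first variation formula \cite[II.3.6]{BH} give $a\leq-\cos\theta$.

For $\sigma>0$, let $z$ be the midpoint of $r(s)$ and $c(\sigma s)$. Convexity gives $b(z)\leq b(y)-\frac s2(1-a\sigma)+o(s)$ as $s\to0$. Comparison gives $d(y,z)\leq\frac s2\sqrt{1+\sigma^2+2\sigma\cos\theta}$. Since $b$ is $1$-Lipschitz, $1-a\sigma\leq\sqrt{1+\sigma^2+2\sigma\cos\theta}$. Letting $\sigma\to0$ yields $a\geq-\cos\theta$.
\end{proof}

By Reshetnyak's quadrilateral inequality \cite[Proposition~2.4]{Sturm},
\begin{equation}\label{eq:resh}
z\mapsto d(z,p)^2-d(z,p')^2 \quad\text{is $2d(p,p')$-Lipschitz.}
\end{equation}
We also use \emph{Ekeland's principle} \cite{Ekeland}. Let $\Phi$ be continuous and bounded below on a complete metric space, let $y$ be a point, and let $\theta>0$. Then there is a point $x$ with
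$$\Phi(x)+\theta\, d(x,y)\leq\Phi(y)\qquad\text{and}\qquad \Phi(z)\geq\Phi(x)-\theta\, d(x,z)\ \text{ for all } z.$$

\subsection{Two-dimensional spaces}\label{subsec:dim}
A CAT(0) space $Z$ has \emph{dimension at most $2$}, in the sense of Kleiner, if in every $\Sigma_yZ$ any two geodesics with a common initial point make an angle of $0$ or $\pi$. Equivalently, all compact subsets of $Z$ have covering dimension at most $2$ \cite[Theorem~A]{Kleiner}. Throughout this subsection $Z$ has dimension at most $2$.

\begin{lem}\label{lem:link}
Let $\Sigma=\Sigma_yZ$.
\begin{enumerate}
\item Let $u$ be an interior point of a geodesic $c$ in $\Sigma$, and let $0<d(v,u)<\pi$. Then $u$ is not a local maximum of $d(v,\cdot)$ on $c$.
\item Let $d(e^+,e^-)=\pi$, and let $v,v'$ be at distance $\pi/2$ from both $e^+$ and $e^-$. If $d(v,v')\leq\pi/2$, then $v=v'$.
\end{enumerate}
\end{lem}
\begin{proof}
Recall that a local geodesic of length at most $\pi$ in $\Sigma$ is a geodesic.

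(1) One of the two halves of $c$ at $u$ makes a nonzero angle with $[u,v]$, and so makes the angle $\pi$. A short piece of this half extends $[v,u]$ to a longer geodesic.

(2) The path $[e^-,v]\cup[v,e^+]$ is a geodesic. If $v\neq v'$, then as in (1) one of its halves extends $[v',v]$ to a geodesic. So $e^+$ or $e^-$ is at distance more than $\pi/2$ from $v'$, a contradiction.
\end{proof}

\begin{lem}\label{lem:treecrit}
Let $Y\subset Z$ be closed and convex. Suppose that at every $y\in Y$ some direction in $\Sigma_yZ$ is perpendicular to all geodesics of $Y$ leaving $y$. Then $Y$ is an $\R$-tree. In particular, if $\R\times Y$ is the parallel set of a line in $Z$, then $Y$ is an $\R$-tree.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:link}(1), the CAT(1) space $\Sigma_yY$ contains no nonconstant geodesic. So all angles in $Y$ are $0$ or $\pi$. Given $x,y,z\in Y$, let $p$ be the projection of $y$ to $[x,z]$. The angles $\angle_p(y,x)$ and $\angle_p(y,z)$ are at least $\pi/2$ when they are defined, so they equal $\pi$. Thus $p$ lies on all three sides of the triangle.
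\end{proof}

The next lemma is an elementary case of the rigidity of top-dimensional flats; compare \cite{KL}.

\begin{lem}\label{lem:rigid}
Let $E\subset Z$ be a $2$-flat, let $u\in E$ and let $\kappa>0$. Suppose that an isometry $g$ of $Z$ satisfies $d(u',gu')\leq\kappa$ for all $u'\in E$ with $d(u,u')=2\kappa$. Then $gu\in E$.
\end{lem}
\begin{proof}
Suppose that $y=gu$ is not in $E$. Let $p$ be its projection to $E$, and let $v$ be the direction of $[y,p]$ at $y$. For $u'$ as in the statement we have $\angle_y(p,u')\leq\pi/2$. We also have $\angle_y(u',gu')\leq\pi/6$, since $d(y,gu')=2\kappa$ and $d(u',gu')\leq\kappa$. So the circle $\Sigma_y(gE)$ lies within distance $2\pi/3$ of $v$. A point of this circle farthest from $v$ contradicts Lemma~\ref{lem:link}(1).
\end{proof}

\subsection{Ultralimits and past results}
Fix a non-principal ultrafilter on $\mathbb N$. Limits in $n$, the symbols $o(\cdot)$ and $O(\cdot)$, and the words ``almost every $n$'' refer to it. We will often use the \emph{diagonal principle}: if for each $k$ a statement $P(k,n)$ holds for almost every $n$, then there are $k_n\to\infty$ such that $P(k_n,n)$ holds for almost every $n$. Indeed, let $k_n$ be the largest $k\leq n$ for which $P(k,n)$ holds.

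Ultralimits of CAT(0) spaces are CAT(0), and their geodesic segments are limits of geodesic segments. We need three further results.

\begin{thm}\label{thm:past}\leavevmode
\begin{enumerate}
\item An ultralimit of CAT(0) spaces of dimension at most $2$ has dimension at most $2$ \textup{(\cite[Lemma~11.1]{Lytchak}; see also \cite[Proposition~6]{IK})}.
\item If a proper CAT(0) space of rank at most two has a cocompact isometry group, then its asymptotic cones have dimension at most $2$ \textup{\cite[Theorem~C]{Kleiner}}.
\item If $G$ acts geometrically on a proper CAT(0) space, then every amenable subgroup of $G$ is virtually abelian \textup{\cite[Corollaries~B and~C]{AB}}.
\end{enumerate}
\end{thm}

\section{Short commutators}\label{sec:commutators}

In this section $G$ acts on $X$ as in Theorem~\ref{thm:A} or Theorem~\ref{thm:C}. In the second case, too, the elements of $G$ are semisimple and the finite subgroups have bounded order \cite[II.6.10, II.2.8]{BH}. In both cases $m$ denotes a bound on these orders. We use the standard fact that a finitely generated finite-by-(virtually abelian) group is virtually abelian; a proof is in \cite[Section~5]{GJN}.

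\begin{lem}\label{lem:flatstab}
Let $H\leq G$ be finitely generated and let $F\subset X$ be a $2$-flat. If $hF$ is at finite Hausdorff distance from $F$ for all $h\in H$, then $H$ is virtually abelian.
\end{lem}
\begin{proof}
The flats $hF$ are parallel to $F$, so $H$ preserves the parallel set $\R^2\times Y$ of $F$. The factor $Y$ is bounded. Indeed, it is a point if $X$ has dimension at most $2$. In the other case an unbounded $Y$ would contain a ray, contrary to Theorem~\ref{thm:past}(2). So $H$ fixes the circumcenter $y$ of $Y$ and acts properly on $\R^2\times\{y\}$. By Bieberbach's theorem, $H$ is finite-by-(virtually abelian).
\end{proof}

For a symmetric set $S\subset G$, define the symmetric set
$$ D(S):=\{[u,v] : u,v\in S^{6m+3}\}. $$
We write $D^j$ for the $j$-th iterate of $D$.

\begin{prop}\label{prop:D}
If $\la D(S)\ra$ is virtually abelian, then so is $H=\la S\ra$.
\end{prop}
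\begin{proof}
For $0\leq j\leq 3m$, let $A_j$ be generated by the elements $g[u,v]g^{-1}$ with $u,v\in S^3$ and $g\in S^j$. These elements lie in $D(S)$, so $A_j$ is virtually abelian. By the Flat Torus Theorem \cite[II.7.1]{BH}, its rank is at most $2$. Moreover $sA_js^{-1}\leq A_{j+1}$ for $s\in S$.

The rank increases at most twice. So for some $i\in\{0,m,2m\}$ the groups $A_i,\dots,A_{i+m}$ have the same rank $r$. Then $H$ commensurates $A_i$. A finite-index subgroup $A\cong\Z^r$ of $A_i$ acts cocompactly by translations on an $r$-flat $F$. For $h\in H$, the group $A\cap hAh^{-1}$ acts cocompactly on both $F$ and $hF$, so these flats are at finite Hausdorff distance. If $r=2$, we conclude by Lemma~\ref{lem:flatstab}.

If $r=1$, then $H$ acts on the parallel set $\R\times Y$ of $F$, and we let $\tau\colon H\to\Isom(\R)$ be the action on the first factor. If $r=0$, we let $\tau$ be trivial. In both cases $\tau$ is injective on $A$, so $K_j:=A_j\cap\ker\tau$ is finite for $i\leq j\leq i+m$. These $m+1$ nested groups have order at most $m$, so $K_j=K_{j+1}$ for some $j$. Since $sK_js^{-1}\leq K_{j+1}$ for $s\in S$, this group $K_j$ is normal in $H$.

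Let $H^+$ be the preimage under $\tau$ of the group of translations. It has index at most $2$, so it is generated by $S^3\cap H^+$. The commutators of these generators lie in $A_0\cap\ker\tau\leq K_j$. Hence $H^+$ is finite-by-abelian.
\end{proof}

\section{Blow-ups and almost invariant convex functions}\label{sec:blowups}

From now until the end of Section~\ref{sec:proof}, we assume that Theorem~\ref{thm:A} fails for some $m$ (\emph{Case A}), or that Theorem~\ref{thm:C} fails for some action of $G$ on $X$ (\emph{Case C}). So we have groups $G_n$ acting on spaces $X_n$, symmetric sets $S_n\subset G_n$ and finitely supported probability measures $\mu_n$ on $G_n$, such that $\la S_n\ra$ is not virtually abelian and
$$ \max_{s\in S_n}\|s\mu_n-\mu_n\|_1\to0 .$$
In Case C, $G_n=G$ and $X_n=X$. The cardinality of $S_n$ may be unbounded.

\subsection{Blow-ups}
A \emph{scale} is a sequence $\lambda=(\lambda_n)$ of positive numbers, which in Case C is required to tend to infinity. For a scale $\lambda$ and points $x_n\in X_n$, the \emph{blow-up} $Z(x,\lambda)$ is the ultralimit of $(X_n,d/\lambda_n,x_n)$. By Theorem~\ref{thm:past}, every blow-up has dimension at most $2$. We use the same letter for a sequence of points and the point it represents. Convex $1$-Lipschitz functions $b_n$ on $X_n$ have a convex $1$-Lipschitz \emph{limit} on $Z(x,\lambda)$, namely
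$$ b(z)=\lim \frac{b_n(z_n)-b_n(x_n)}{\lambda_n}. $$

Let $T=(T_n)$ be a sequence of symmetric sets $T_n\subset G_n$. Put $[T]=\prod_nT_n$, and let $M_T$ be the subgroup of $\prod_nG_n$ generated by $[T]$. We write $\varphi_T(z_n)$ for $\varphi_{T_n}(z_n)$. If $\varphi_T(x_n)=O(\lambda_n)$, then $M_T$ acts on $Z(x,\lambda)$ by isometries. We say that $T$ \emph{fixes} a point $z$ of $Z(x,\lambda)$ if $\varphi_T(z_n)=o(\lambda_n)$. This is equivalent to $M_T$ acting and fixing $z$.

\begin{defn}
The sequence $T$ is \emph{large} if, for some constant $N$ and almost every $n$, we have $T_n\subset S_n^N$ and $\la T_n\ra$ is not virtually abelian.
\end{defn}

The sequence $S$ is large. If $T$ is large, then so is $D(T)=(D(T_n))$, by Proposition~\ref{prop:D}. Note that $[D^j(T)]$ lies in the $j$-th derived subgroup of $M_T$.

Fix points $o_n\in X_n$. For $a,a'\in G_n$, consider the convex $1$-Lipschitz functions
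$$ b_a=d(\cdot,ao_n),\qquad b_{aa'}=d\big(\cdot,[ao_n,a'o_n]\big), $$
and their averages
$$ f_n=\sum_a\mu_n(a)\,b_a,\qquad h_n=\sum_{a,a'}\mu_n(a)\mu_n(a')\,b_{aa'} .$$
We denote the limits of $f_n$ and $h_n$ in any blow-up by $f$ and $h$.

\begin{lem}\label{lem:invariant}
Let $T$ be large. The functions $f_n\circ g-f_n$ and $h_n\circ g-h_n$ are $o(1)$-Lipschitz, uniformly in $g\in T_n$. Consequently, if $M_T$ acts on a blow-up, then its elements change $f$ and $h$ by additive constants, and $[M_T,M_T]$ preserves $f$ and $h$.
\end{lem}
\begin{proof}
Precomposing with $g$ has the effect of replacing $\mu_n$ by $g^{-1}\mu_n$. So both differences have Lipschitz constant at most $2\|g\mu_n-\mu_n\|_1$, which tends to $0$ since $T_n\subset S_n^N$. The additive constants define homomorphisms $M_T\to\R$.
\end{proof}

\subsection{Choosing base points}
The next lemma finds a point that is almost critical for a given almost invariant function, and at which the limit action has no fixed point.

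\begin{lem}\label{lem:base}
Let $T$ be large and let $y_n\in X_n$. Let $u_n\colon X_n\to[0,\infty)$ be continuous and convex. Suppose that $u_n\circ g-u_n$ is $\eta_n^2$-Lipschitz for all $g\in T_n$, where $\eta_n>0$ and $\eta_n\to0$. Then there are points $x_n$ such that:
\begin{enumerate}
\item $u_n(x_n)+\eta_n\varphi_T(x_n)\leq u_n(y_n)+\eta_n\varphi_T(y_n)$;
\item for almost every $n$, we have $u_n(z)\geq u_n(x_n)-3\eta_nd(x_n,z)$ for all $z\in X_n$;
\item $\lambda_n:=\varphi_T(x_n)$ is a scale, and $M_T$ has no fixed point in $Z(x,\lambda)$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Ekeland's principle to $u_n+\eta_n\varphi_{T_n}$ with $\theta=\eta_n^2$. We get points $x_n$ satisfying (1) and
\begin{equation}\label{eq:ekeland}
u_n(z)+\eta_n\varphi_T(z)\geq u_n(x_n)+\eta_n\lambda_n-\eta_n^2\,d(x_n,z)\qquad\text{for all }z .
\end{equation}
Since $\varphi_T$ is $2$-Lipschitz, (2) follows.

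Point stabilizers are finite, so $\lambda_n>0$ for almost every $n$. Suppose that we are in Case C and that $\lambda_n=O(1)$. Since the action is geometric, almost all $T_n$ are conjugate to one finite set $T'$. Translates of the measures $\mu_n$ show that $\Fol(T')=0$. By Theorem~\ref{thm:past}(3) the group $\la T'\ra$ is virtually abelian, a contradiction. So $\lambda$ is a scale.

For $g,g'\in M_T$, the function $u_n\circ g_n-u_n$ is $O(\eta_n^2)$-Lipschitz and $d(x_n,g'_nx_n)=O(\lambda_n)$. Hence
$$ u_n(g_ng_n'x_n)-u_n(g_n'x_n)-u_n(g_nx_n)+u_n(x_n)=o(\eta_n\lambda_n). $$
Define
$$ \chi(g)=\lim\frac{u_n(g_nx_n)-u_n(x_n)}{\eta_n\lambda_n}. $$
By (2), $\chi(g)\geq-3d(x,gx)$. Taking $g'=g^{-1}$ above gives $|\chi(g)|\leq3d(x,gx)$, and taking general $g'$ shows that $\chi$ is a homomorphism.

Suppose that $M_T$ has a fixed point. Then the orbit of $x$ is bounded, so $\chi=0$. Let $A$ be the set of points of $Z(x,\lambda)$ that have a representative $(z_n)$ with $u_n(z_n)\leq u_n(x_n)+o(\eta_n\lambda_n)$. This set is convex and contains the orbit of $x$. By \eqref{eq:ekeland}, $\lim\varphi_T(z_n)/\lambda_n\geq1$ for all $z\in A$, and hence for all $z$ in the closure of $A$. But this closure contains the circumcenter of the orbit, which is a fixed point. This is a contradiction.
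\end{proof}

\subsection{Tripods and trees}
The function $f$ alone may fail to detect branching: in the product of a line and a tree it can be constant, if $\mu_n$ is concentrated far out along the line. This is the reason for introducing $h$. A \emph{tripod} is an isometrically embedded tree that consists of three legs of the same positive length.

\begin{lem}\label{lem:tripod}
Suppose that $f+h$ is constant on a tripod in a blow-up $Z=Z(x,\lambda)$. Let $y$ be the midpoint of one leg. Then there is a geodesic direction $v$ at $y$, perpendicular to both directions of that leg, such that
$$\partial_yf(u)=-\cos\angle(v,u)$$
for every geodesic direction $u$ at $y$.
\end{lem}
\begin{proof}
Let $z^1,z^2,z^3$ be the ends of the tripod, and let $z_n^{ij}$ be the midpoint of $z^i_n$ and $z^j_n$. For a convex function $b$ on $X_n$, put
$$\Delta_n(b)=\frac1{\lambda_n}\sum_{i<j}\big(b(z_n^i)+b(z_n^j)-2b(z_n^{ij})\big)\geq0 .$$
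If $b_n$ are convex and $1$-Lipschitz and $\Delta_n(b_n)\to0$, then their limit is affine on the three segments $[z^i,z^j]$. Its outward slopes on the three legs are then pairwise opposite, so it is constant on the tripod.

By hypothesis $\Delta_n(f_n)+\Delta_n(h_n)\to0$. So we can choose $a_n\in G_n$ with
$$\Delta_n(b_{a_n})+\sum_{a'}\mu_n(a')\Delta_n(b_{a_na'})\to0.$$
By Markov's inequality there are sets $A_n\subset G_n$ with $\mu_n(A_n)\to1$ such that $\Delta_n(b_{a'})+\Delta_n(b_{a_na'})\to0$ uniformly in $a'\in A_n$. Thus for every $a'\in\prod A_n$, the limit functions $b_a$, $b_{a'}$ and $b_{aa'}$ are constant on the tripod.

Fix such a sequence $a'$. The distance from $y_n$ to $[a_no_n,a_n'o_n]$ is not $o(\lambda_n)$, since otherwise the whole tripod would lie in a limit of segments. Consider the geodesics from $y_n$ to $a_no_n$, to $a_n'o_n$, and to the nearest point of $[a_no_n,a_n'o_n]$. They converge to nonconstant geodesics leaving $y$, with directions $v$, $v'$ and $v''$. Along these, the functions $b_a$, $b_{a'}$ and $b_{aa'}$ respectively decrease at unit speed. By Lemma~\ref{lem:variation}, all three directions are perpendicular to the leg.

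The distance to a segment does not increase along a geodesic that ends on the segment. So $\partial_yb_{aa'}(v)\leq0$ and $\partial_yb_{aa'}(v')\leq0$. By Lemma~\ref{lem:variation}, both $v$ and $v'$ are within $\pi/2$ of $v''$. Now Lemma~\ref{lem:link}(2) gives $v'=v''=v$. Note that $v$ does not depend on $a'$.

It remains to average over $a'$. Let $c$ be a geodesic leaving $y$ in the direction $u$, and put $\gamma=-\cos\angle(v,u)$. For each $a'\in\prod A_n$, the difference quotients $q_j(a')=j\big(b_{a'}(c(1/j))-b_{a'}(y)\big)$ decrease to $\gamma$ as $j\to\infty$. This convergence is uniform in $a'$. Otherwise there is $\theta>0$ such that for every $j$ some $a'$ has $q_i(a')>\gamma+\theta$ for all $i\leq j$. The diagonal principle then gives one $a'$ with $q_i(a')\geq\gamma+\theta$ for all $i$, which is impossible. Since $\mu_n(A_n)\to1$, the $j$-th difference quotient of $f$ lies between $\inf q_j$ and $\sup q_j$. Therefore $\partial_yf(u)=\gamma$.
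\end{proof}

\begin{lem}\label{lem:tree}
Let $M_T$ act without a fixed point on a complete $\R$-tree $Y$, and suppose that $[T]y_0$ is bounded for some $y_0\in Y$. Let $B\colon Y\to\R$ be convex and invariant under $M'=[M_T,M_T]$. Then either $B$ is constant on a tripod, or $[D^2(T)]$ fixes two distinct points of $Y$.
\end{lem}
\begin{proof}
Suppose first that $M'$ contains a hyperbolic element. Then $M'$ has a unique minimal invariant subtree $Y_0$, the union of its axes \cite[Proposition~3.1]{CM}. This subtree is $M_T$-invariant. It lies in every nonempty sublevel set of $B$, so $B$ is constant on it. If $Y_0$ contains no tripod, then it is a line, and the second derived subgroup of $M_T$ fixes it pointwise.

Now suppose that all elements of $M'$ are elliptic. Then any two of them have a common fixed point, as otherwise their product would be hyperbolic. Let
$$V=\{g^{-1}vg : g\in[T],\ v\in[D^2(T)]\}\subset M'.$$
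For $v\in V$, let $p_v$ be the projection of $y_0$ to $\Fix(v)$. These points are at bounded distance from $y_0$. Any two of them, $p_v$ and $p_{v'}$, lie on a geodesic from $y_0$ to $\Fix(v)\cap\Fix(v')$, and the farther one is fixed by both $v$ and $v'$. So all the $p_v$ lie on one segment issuing from $y_0$, and their supremum $y$ is fixed by $V$. Thus $[D^2(T)]$ fixes $gy$ for every $g\in[T]$. These points are not all equal, because $M_T$ does not fix $y$.
\end{proof}

\section{Fixed discs}\label{sec:discs}

The measures $\mu_n$ play no role in this section. This allows us to apply $D$ an unbounded number of times.

\begin{prop}\label{prop:disc}
No large sequence fixes pointwise a flat $2$-dimensional disc in a blow-up.
\end{prop}
\begin{proof}
Suppose that a large sequence $T$ fixes such a disc in a blow-up at scale $\lambda$. We may assume that the disc has radius $1$. Let $e_1,\dots,e_4$ be the unit vectors on the coordinate axes of $\R^2$ in cyclic order, with indices read modulo $4$.

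\smallskip
\emph{Step 1: five points at which we see a cross at every small scale.}
For each integer $k$, choose representatives of the nine points $p^i=e_i$, $y^i=e_i/k$ and $y^0=0$ of the disc. By the diagonal principle, we obtain $k_n\to\infty$ and points $p^1_n,\dots,p^4_n,y^0_n,\dots,y^4_n\in X_n$ with the following properties:
\begin{itemize}
\item their mutual distances differ by at most $\lambda_n/k_n^2$ from $\lambda_n$ times the Euclidean distances for $k=k_n$;
\item $\varphi_T\leq\lambda_n/k_n^2$ at these points;
\item $\rho_n:=\lambda_n/k_n$ is a scale.
\end{itemize}

The function $\Phi_n=\sum_id(\cdot,p_n^i)$ is bounded below by $d(p_n^1,p_n^3)+d(p_n^2,p_n^4)$. It follows that $\Phi_n(y_n^a)-\inf\Phi_n=O(\rho_n/k_n)$ for $0\leq a\leq4$. Apply Ekeland's principle with $\theta=k_n^{-1/2}$. We get points $x_n^a$ with $d(x_n^a,y_n^a)=o(\rho_n)$ at which all directional derivatives of $\Phi_n$ are at least $-k_n^{-1/2}$.

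Fix $a$, and let $\angle_{ij}$ be the angle at $x_n^a$ between $p_n^i$ and $p_n^j$. The first variation formula in the direction of $p^i_n$ gives
$$ 1+\cos\angle_{i,i+2}+\cos\angle_{i,i+1}+\cos\angle_{i,i-1}\leq k_n^{-1/2}. $$
The angles $\angle_{i,i\pm1}$ are at most the corresponding comparison angles, which tend to $\pi/2$. Hence $\angle_{i,i+2}\to\pi$ and $\angle_{i,i+1}\to\pi/2$.

Let $r_n^{a,i}$ be the unit speed geodesic from $x_n^a$ to $p_n^i$. The comparison angle at $x^a_n$ between any points of $r_n^{a,i}$ and $r_n^{a,j}$ lies between $\angle_{ij}$ and the comparison angle of the endpoints. We conclude:
\begin{itemize}
\item[($*$)] For any $0<t_n\leq\rho_n$, the geodesics $r_n^{a,1},\dots,r_n^{a,4}$ converge to a cross in the ultralimit of $(X_n,d/t_n,x_n^a)$.
\end{itemize}

\smallskip
\emph{Step 2: halving the displacement.}
Put $L=16(6m+3)^2$, so that $D^2(V)\subset V^L$ for every symmetric set $V$. Put $\kappa=1/(10(L+2))$. For a symmetric set $V\subset G_n$ and $0<t\leq\rho_n$, call the pair $(V,t)$ \emph{good} if $\varphi_V\leq\kappa t$ at all the points $x_n^a$ and $r_n^{a,i}(t)$. We have $\varphi_T=o(\rho_n)$ at the points $x_n^a$ and $p_n^i$. So by convexity, $(T_n,\rho_n)$ is good for almost every $n$.

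We claim that there is a constant $C\geq0$, with $C=0$ in Case A, such that for almost every $n$,
\begin{equation}\label{eq:halve}
(V,t)\text{ good and }t>C\quad\Longrightarrow\quad(D^2(V),t/2)\text{ good}.
\end{equation}
If not, there are counterexamples $(V_n,t_n)$ for almost every $n$, where $t=(t_n)$ is a scale. (In Case C this uses the diagonal principle.) We may assume that the conclusion fails for an index $a$ that does not depend on $n$.

By ($*$) and Lemma~\ref{lem:cross}, the blow-up $Z(x^a,t)$ contains a flat $E=\R^2$ in which $(x_n^a)$ represents $0$ and $(r_n^{a,i}(t_n))$ represents $e_i$. Let $Q\subset E$ be the square with vertices $e_i$. Each $g\in[V]$ moves these vertices, and hence all points of $Q$, by at most $\kappa$. Let $Q'$ be the set of points of $Q$ at distance at least $2\kappa$ from its boundary. By Lemma~\ref{lem:rigid}, $gQ'\subset E$. So $g$ agrees on $Q'$ with an isometry $\bar g$ of $E$. It preserves orientation, because it moves the points of $\frac12Q$ by at most $\kappa$. The isometry associated with $g^{-1}$ is $\bar g^{-1}$.

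The distance from $\frac12Q$ to the boundary of $Q$ exceeds $(L+2)\kappa$. So if we apply at most $L$ elements of $[V]$ in succession to a point of $\frac12Q$, all the images lie in $Q'$. Thus a word of length at most $L$ in elements $g\in[V]$ acts on $\frac12Q$ as the same word in the isometries $\bar g$. The group of orientation-preserving isometries of $\R^2$ is metabelian. Hence $D^2(V)$ fixes $\frac12Q$ pointwise. This means that $\varphi_{D^2(V)}=o(t_n)$ at $x_n^a$ and at the points $r_n^{a,i}(t_n/2)$, contrary to the choice of $(V_n,t_n)$. The claim is proved.

\smallskip
\emph{Step 3: the contradiction.}
By Proposition~\ref{prop:D}, for almost every $n$ none of the groups $\la D^{2j}(T_n)\ra$, $j\geq0$, is virtually abelian.

In Case A, fix an $n$ for which this statement and \eqref{eq:halve} hold and $(T_n,\rho_n)$ is good. The displacement of $D^{2j}(T_n)$ at $x_n^0$ tends to $0$ as $j\to\infty$. By properness, $D^{2j}(T_n)$ fixes $x_n^0$ for large $j$, and so it generates a finite group. This is a contradiction.

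In Case C, we may take $C>0$. Apply \eqref{eq:halve} until $t\leq C$. We obtain symmetric sets $V_n$ such that $\la V_n\ra$ is not virtually abelian and $\varphi_{V_n}\leq\kappa C$ at $x_n^0,\dots,x_n^4$. After translating by elements of $G$, we may assume that the points $x_n^0$ lie in a compact set. Then almost all $V_n$ equal one finite set $V$.

By ($*$) with $t_n=1$, the geodesics $r_n^{0,i}$ converge to a cross in $X$. The segments $[x_n^0,x_n^i]$ converge to the same four rays, because their lengths tend to infinity and the comparison angle at $x_n^0$ between $x_n^i$ and $p_n^i$ tends to $0$. So $\varphi_V\leq\kappa C$ on the cross, and hence on its convex hull, which is a $2$-flat. By Lemma~\ref{lem:flatstab}, $\la V\ra$ is virtually abelian. This is again a contradiction.
\end{proof}

\section{Fixed segments}\label{sec:segments}

This section is devoted to the following statement.

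\begin{prop}\label{prop:segment}
No large sequence fixes two distinct points $p,q$ of a blow-up such that $f$ is constant on $[p,q]$.
\end{prop}

Suppose that a large sequence $T$ does fix such points in a blow-up $Z$. Put $\ell_n=d(p_n,q_n)$. We say that a sequence of points has \emph{position} $s\in[0,1]$ if it represents the point of $[p,q]$ at distance $s\,d(p,q)$ from $p$. We first show that, at its own scale, every large sequence of short words in $T$ translates along the segment.

\begin{lem}\label{lem:translate}
Let $U$ be large, with $U_n\subset T_n^N$ for some constant $N$, and let $0<s<1$. There is a sequence $x$ with position $s$ such that $\lambda_n:=\varphi_U(x_n)$ is a scale and the following hold.
\begin{enumerate}
\item Some sequence $x'$ with position $s$ satisfies $\varphi_{D(U)}(x_n')=o(\lambda_n)$.
\item Some $g\in[U]$ satisfies $\lambda_n=O\big(d(z_n,g_nz_n)\big)$ for every sequence $z$ that has a position different from $s$.
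\end{enumerate}
\end{lem}
\begin{proof}
Let $y_n\in[p_n,q_n]$ be at distance $s\ell_n$ from $p_n$, and put
$$ u_n=\frac{(1-s)\,d(\cdot,p_n)^2+s\,d(\cdot,q_n)^2}{\ell_n}. $$
The CAT(0) inequality says that $u_n\geq u_n(y_n)+d(\cdot,y_n)^2/\ell_n$. We have $\varphi_U=o(\ell_n)$ on $[p_n,q_n]$. So by \eqref{eq:resh}, the functions $u_n\circ g-u_n$ with $g\in U_n$ are uniformly $o(1)$-Lipschitz. Let $x$ and $\lambda$ be given by Lemma~\ref{lem:base}.

Part (1) of that lemma gives $\lambda_n\leq\varphi_U(y_n)=o(\ell_n)$ and $d(x_n,y_n)=o(\ell_n)$. So $x$ has position $s$. The derivative of $u_n$ at $x_n$ in the direction of $p_n$ is
$$-2s(1-s)\big(1+\cos\angle_{x_n}(p_n,q_n)\big)+o(1).$$
By part (2), $\angle_{x_n}(p_n,q_n)\to\pi$. Hence $[x_n,p_n]$ and $[x_n,q_n]$ converge to the two halves of a line $\Lambda$ in $Z'=Z(x,\lambda)$. Let $\R\times Y$ be its parallel set. By Lemma~\ref{lem:treecrit}, $Y$ is a complete $\R$-tree.

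An element of $U_n$ moves $x_n$ by at most $\lambda_n$, and it moves $p_n$ and $q_n$ by $o(\ell_n)$. By convexity, each element of $[U]$ moves the points of $\Lambda$ by at most $1$. So $M_U$ preserves $\R\times Y$ and acts on the factor $\R$ by translations.

Since $f$ is constant on $[p,q]\subset Z$, both $f_n(p_n)-f_n(x_n)$ and $f_n(q_n)-f_n(x_n)$ are $o(\ell_n)$. By convexity, the limit function $f$ on $Z'$ is at most $0$ on $\Lambda$. It is therefore bounded above, and hence constant, on each line $\R\times\{y\}$.

We claim that $M_U$ fixes a point of $Y$. Suppose not. The commutator subgroup of $M_U$ preserves $\{0\}\times Y$, and it preserves $f+h$ by Lemma~\ref{lem:invariant}. So Lemma~\ref{lem:tree} applies. If $[D^2(U)]$ fixes two points of $Y$, then it fixes a flat strip in $Z'$, contrary to Proposition~\ref{prop:disc}. So $f+h$ is constant on a tripod in $\{0\}\times Y$. Let $y$ and $v$ be as in Lemma~\ref{lem:tripod}, and let $u$ be a direction of the factor $\R$ at $y$. Since $\partial_yf(u)=0$, we get $\angle(v,u)=\pi/2$. Both $u$ and $v$ are perpendicular to the leg through $y$, which contradicts Lemma~\ref{lem:link}(2). This proves the claim.

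Thus $M_U$ acts by translations on a line in $Z'$. Every point $x'$ of this line is fixed by $D(U)$, and it has position $s$ because $\lambda_n=o(\ell_n)$. This proves (1).

Since $M_U$ has no fixed point in $Z'$, some $g\in[U]$ translates the factor $\R$ by a distance $\tau>0$. Let $z$ have a position different from $s$. The comparison angle at $x_n$ between $z_n$ and one of $p_n,q_n$ tends to $0$. So $[x_n,z_n]$ converges in $Z'$ to a ray $r\subset\Lambda$. Replacing $g$ by $g^{-1}$ does not change displacements, so we may assume that $g$ translates in the direction of $r$. By the triangle inequality,
$$ \lim\frac{d(g_nx_n,z_n)-d(x_n,z_n)}{\lambda_n}\leq\lim_{t\to\infty}\big(d(gx,r(t))-t\big)=-\tau .$$
As $d(x_n,z_n)=d(g_nx_n,g_nz_n)$, we get $\lim d(z_n,g_nz_n)/\lambda_n\geq\tau$. This proves (2).
\end{proof}

The idea is now that a segment almost fixed by second commutators is almost unique, by Proposition~\ref{prop:disc}. So $T$ almost preserves it, and then the first commutators cannot translate along it.

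\begin{proof}[Proof of Proposition~\ref{prop:segment}]
Put $U=D(T)$, $V=D(U)$ and $W_n=\bigcup_{g\in T_n}gV_ng^{-1}$. These three sequences are large and consist of words of bounded length in $T$. Apply Lemma~\ref{lem:translate} to $U$ with $s=\frac12$. We get a scale $\lambda$ and a sequence $x'$ with position $\frac12$ such that $\varphi_V(x'_n)=o(\lambda_n)$. We will find a sequence with position $\frac14$ at which $\varphi_U=o(\lambda_n)$, contradicting part (2) of the lemma.

Apply the lemma to $W$ with $s=\frac18$. We get a sequence $y^-$ with position $\frac18$ and an element of $[W]$ as in part (2). This element has the form $gvg^{-1}$ with $g\in[T]$ and $v\in[V]$. It moves the sequence $gx'$, which has position $\frac12$, by $o(\lambda_n)$. Hence $\varphi_W(y_n^-)=o(\lambda_n)$. In the same way we find $y^+$ with position $\frac38$ and $\varphi_W(y_n^+)=o(\lambda_n)$.

Let $\sigma_n\colon[-2R_n,2R_n]\to X_n$ be the unit speed geodesic from $y_n^-$ to $y_n^+$, so that $R_n/\ell_n\to\frac1{16}$. By convexity, $\varphi_W=o(\lambda_n)$ and $\varphi_T=o(\ell_n)$ uniformly on $\sigma_n$. By the definition of $W$,
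\begin{equation}\label{eq:V}
\varphi_V=o(\lambda_n)\quad\text{uniformly on the segments }g\sigma_n,\ g\in T_n .
\end{equation}
Put
$$\delta_n=\max\big\{d(g\sigma_n(t),\sigma_n) : g\in T_n,\ |t|\leq R_n\big\}=o(\ell_n).$$

We claim that $\delta_n=o(\lambda_n)$. Otherwise $\lambda_n=O(\delta_n)$, so $\delta$ is a scale. Let $g_n$ and $t_n$ attain the maximum, and consider the blow-up at scale $\delta$ based at $g_n\sigma_n(t_n)$. In it, $\sigma_n$ and $g_n\sigma_n$ converge to lines. The function $t\mapsto d(g_n\sigma_n(t),\sigma_n)$ is convex, nonnegative and $o(\ell_n)$ on $[-2R_n,2R_n]$. So it is $o(1)$-Lipschitz on $[-\frac32R_n,\frac32R_n]$. Hence the two lines are at constant distance $1$, and they bound a flat strip \cite[II.2.13]{BH}. By \eqref{eq:V}, $V$ fixes both lines pointwise, and so it fixes the strip. This contradicts Proposition~\ref{prop:disc}, and the claim follows.

For $g\in T_n$ and $|t|\leq R_n$, let $\sigma_n(\psi_g(t))$ be the projection of $g\sigma_n(t)$ to $\sigma_n$. Then $|\psi_g(t)-t|=o(\ell_n)$, and $|\psi_g(t)-\psi_g(t')|$ differs from $|t-t'|$ by at most $2\delta_n$. If $|t-t'|\geq R_n$, then $\psi_g(t)-\psi_g(t')$ and $t-t'$ have the same sign, so $\psi_g(t)-t$ and $\psi_g(t')-t'$ differ by at most $2\delta_n$. Every $t$ is at distance at least $R_n$ from one of $\pm R_n$. Thus there is $\tau_g=o(\ell_n)$ with
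$$ d\big(g\sigma_n(t),\sigma_n(t+\tau_g)\big)\leq5\delta_n\qquad\text{for }|t|\leq R_n .$$
Iterating, a word $g_1\cdots g_k$ of bounded length in $T_n$ takes $\sigma_n(0)$ to within $5k\delta_n$ of $\sigma_n(\tau_{g_1}+\dots+\tau_{g_k})$. In particular $|\tau_g+\tau_{g^{-1}}|\leq10\delta_n$. The elements of $U_n$ are commutators of words of bounded length, so $\varphi_U(\sigma_n(0))=O(\delta_n)=o(\lambda_n)$. The sequence $(\sigma_n(0))$ has position $\frac14$, which is the promised contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
The growth bounds follow from the bounds on F\o lner constants by \eqref{eq:growth}. So it suffices to derive a contradiction from the assumption of Section~\ref{sec:blowups}.

By Lemma~\ref{lem:invariant}, we may apply Lemma~\ref{lem:base} to $S$ and $u_n=f_n$. We get a blow-up $Z=Z(x,\lambda)$ on which $M_S$ acts without a fixed point, and on which $f$ attains its minimum at $x$. The set $C$ of minima of $f$ is closed and convex. It is $M_S$-invariant, since elements of $M_S$ change $f$ by constants. By Proposition~\ref{prop:segment}, it is enough to find a large sequence that fixes two points of $C$.

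\smallskip
\emph{Step 1: an affine map to a plane.}
Let $\mathcal H$ be the ultralimit of the real Hilbert spaces $L^2(G_n,\mu_n)$, based at $0$. It is a Hilbert space. For $z\in C$, let $\Pi(z)\in\mathcal H$ be represented by the functions
$$ a\mapsto\frac{b_a(z_n)-b_a(x_n)}{\lambda_n}. $$
The map $\Pi$ is $1$-Lipschitz. Let $z,z'\in C$, and let $z''_n$ be the midpoint of $z_n$ and $z_n'$. The functions $a\mapsto\big(b_a(z_n)+b_a(z_n')-2b_a(z_n'')\big)/\lambda_n$ are nonnegative and uniformly bounded. Their means tend to $0$, because $f$ is constant on $C$. So their $L^2$ norms tend to $0$. Thus $\Pi$ is affine along geodesics, and $\Pi(C)$ is convex.

The affine span $E$ of $\Pi(C)$ has dimension at most $2$. Otherwise, choose four points of $C$ with affinely independent images. Iterated geodesic coning gives a continuous map from the $3$-simplex to $C$ whose composition with $\Pi$ is affine and injective. This embeds a $3$-simplex in $Z$, which has dimension at most $2$.

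For $g\in M_S$ we have $\|g_n\mu_n-\mu_n\|_1\to0$. As the integrands are uniformly bounded, it follows that $\|\Pi(gz)-\Pi(gz')\|=\|\Pi(z)-\Pi(z')\|$. So $M_S$ acts on $\Pi(C)$, and hence on $E$, by isometries that make $\Pi$ equivariant. Put $T=S$ if $E$ is a point, and $T=D^3(S)$ otherwise. The group $\Isom(E)$ is solvable of derived length at most $3$. So in both cases $T$ is large and $M_T$ preserves every fiber of $\Pi$.

\smallskip
\emph{Step 2: the fibers are trees.}
The fibers of $\Pi$ are closed and convex. Let $Y$ be the closed convex hull of three distinct points in one fiber. It is separable, and $\Pi$ is constant on it. Applying the diagonal principle to a countable dense subset, we find $a\in\prod G_n$ such that the limit function $b_a$ is constant on $Y$.

Let $y\in Y$. The distance $d(y_n,a_no_n)$ is not $o(\lambda_n)$, as otherwise $b_a$ would be the distance to $y$ up to a constant. So the geodesics $[y_n,a_no_n]$ converge to a nonconstant geodesic along which $b_a$ decreases at unit speed. By Lemma~\ref{lem:variation}, its direction is perpendicular to $Y$. By Lemma~\ref{lem:treecrit}, $Y$ is an $\R$-tree. Hence every fiber of $\Pi$ is a complete $\R$-tree.

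\smallskip
\emph{Step 3: two fixed points.}
Suppose that $M_T$ has a fixed point in every fiber over $\Pi(C)$. Since $M_S$ has no fixed point, $E$ is not a point. So $T$ fixes two distinct points of $C$.

Otherwise $M_T$ acts without a fixed point on some fiber. Apply Lemma~\ref{lem:tree} to this fiber with $B=f+h$. If $f+h$ were constant on a tripod in it, then Lemma~\ref{lem:tripod} would give $y\in C$ and a direction $v$ with $\partial_yf(v)=-1$. This is impossible, because $y$ is a minimum of $f$. So $D^2(T)$ fixes two distinct points of $C$.

In both cases we contradict Proposition~\ref{prop:segment}.
\end{proof}

\section{Applications and sharpness}\label{sec:applications}

\subsection{Two-dimensional complexes and spaces of rank two}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
A CAT(0) polygonal complex with finitely many shapes is complete \cite[I.7.19]{BH} and has dimension at most $2$. Its cellular isometries are semisimple \cite{Bridson}. If a cellular isometry moves a point $x$ by a small enough amount, then it takes $x$ into the open star of $x$, and so it preserves the cell whose interior contains $x$. Hence an action with finite cell stabilizers is proper. Every finite subgroup fixes a point, and so lies in a cell stabilizer. Now apply Theorem~\ref{thm:A}.
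\end{proof}

The corollary applies to fundamental groups of nonpositively curved triangles of finite groups, and to uniform lattices on two-dimensional Euclidean or hyperbolic buildings. It includes the lattices on exotic $\tilde A_2$ buildings, which have property~(T) and are not linear \cite{BCL}, so that neither cubical nor linear methods apply to them.

Theorem~\ref{thm:C} applies to every group acting geometrically on a CAT(0) space whose visual boundary has dimension at most $1$, since the boundary of a $3$-flat is a $2$-sphere. It also applies to the fundamental group of every closed nonpositively curved Riemannian manifold, of any dimension, whose universal cover has no $3$-flat.

\subsection{Sharpness}
The first example adapts the argument used for Baumslag--Solitar groups in \cite{Osin,ABLRSV}. It shows that the F\o lner bounds in Theorems~\ref{thm:A} and~\ref{thm:C} fail when two is replaced by three, even for generating sets of the whole group.

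\begin{ex}\label{ex:LM}
Let $\zeta=(2+i)/(2-i)$. Let $G$ be the HNN extension of the additive group $\Z[i]$ in which $tzt^{-1}=\zeta z$ for $z\in(2-i)\Z[i]$. Leary and Minasyan \cite{LM} showed that $G$ acts geometrically on the product of $\R^2$ and the Bass--Serre tree. The group $G$ is torsion-free and contains a non-abelian free subgroup.

Let $S_n$ consist of $t$ and the elements $5^n$ and $5^ni$ of $\Z[i]$. For $|j|\leq n$ we have
$$ t^j\,\big(5^n\Z[i]\big)\,t^{-j}=(2+i)^{n+j}(2-i)^{n-j}\,\Z[i]\subset\Z[i]. $$
The ideals for $j=n$ and $j=-n$ are coprime, so $S_n$ generates $G$.

Let $W_n$ be the quotient of $\Z^2*\la t\ra$ in which $\Z^2$ commutes with $t^j\Z^2t^{-j}$ for $|j|\leq n$. By the displayed formula, there is a homomorphism $W_n\to G$ that takes the standard generators to $S_n$. For large $n$, the ball of any given radius in $W_n$ maps bijectively to the corresponding ball in the amenable group $\Z^2\wr\Z$. So almost invariant measures on $\Z^2\wr\Z$ lift to $W_n$ and push forward to $G$. Therefore $\Fol(S_n)\to0$.

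The group $G$ does have uniform exponential growth, by \cite{BdlH}. So a proof of uniform exponential growth in higher rank cannot rest on F\o lner constants alone.
\end{ex}

\begin{ex}\label{ex:torsion}
The group $\la a,t\mid a^2,\ [a,t^jat^{-j}]\text{ for }1\leq j\leq n\ra$ is an HNN extension of $(\Z/2)^{n+1}$ along subgroups of index $2$. It acts geometrically on a tree and is not virtually abelian. As $n\to\infty$, these groups converge to the amenable group $\Z/2\wr\Z$, so $\Fol(\{a,t\})\to0$ as in Example~\ref{ex:LM}. Hence the constant $\eps(m)$ in Theorem~\ref{thm:A} must tend to $0$ as $m\to\infty$.
\end{ex}

\end{document}
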